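\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\let\le=\leqslant
\let\ge=\geqslant

\numberwithin{equation}{section}

\begin{document}

\title[Abelian subnormal subgroups in groups of finite exponent]{Abelian subnormal subgroups\\ in groups of finite exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a prime power. It is proved that every locally finite group of exponent $q$ has a series of verbal subgroups, of length bounded in terms of $q$ only, in which each factor is generated by its abelian normal subgroups. Consequences are derived for periodic profinite groups, for verbal subgroups of profinite groups, and for Engel groups.
\end{abstract}

\maketitle

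\section{Introduction}

By an \emph{$\mathscr F$-group} we mean a group that is generated by its abelian normal subgroups. By Fitting's theorem, every element of an $\mathscr F$-group has nilpotent normal closure. Quotients of $\mathscr F$-groups are again $\mathscr F$-groups. A locally finite $p$-group can be very far from this class: there are such groups with no nontrivial abelian subnormal subgroups at all (see \cite[Ch.~6]{rob}).

We show that the situation changes completely when the exponent is finite.

\begin{theorem}\label{main}
For every prime power $q$ there is a number $l(q)$ such that every locally finite group of exponent dividing $q$ has a series of verbal subgroups of length at most $l(q)$ all of whose factors are $\mathscr F$-groups.
\end{theorem}

Zelmanov's solution of the Restricted Burnside Problem \cite{zel90,zel91} bounds the order of a finite group of exponent $q$ in terms of $q$ and the number of generators. Theorem~\ref{main}, whose proof uses that solution, describes the structure of these groups independently of the number of generators. The factors cannot be made abelian. Razmyslov \cite{raz} constructed insoluble locally finite groups of exponent $4$ and of every prime exponent $p\ge5$, and there are even nontrivial perfect locally finite $p$-groups of finite exponent \cite{vlw}.

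\begin{corollary}\label{c-baer}
Every nontrivial locally finite $p$-group of finite exponent has a nontrivial abelian subnormal subgroup of defect at most~$2$. If the group is characteristically simple, then it is an $\mathscr F$-group.
\end{corollary}

These results can be viewed as group analogues of Kostrikin's theorem that a nonzero $n$-Engel Lie algebra of characteristic $p>n$ has a nonzero abelian ideal \cite{kos}. That theorem does not cover the Lie algebras arising from exponent $p^e$ with $e>1$. Even for prime exponent it does not transfer directly to groups, since an abelian ideal of the associated Lie ring only gives commutation modulo commutators of greater weight.

The closest earlier work is that of Ren and Yue \cite{ry}, who proved that the locally finite groups of a given exponent form a finitely based variety. Their key result is that a nontrivial locally finite $p$-group of finite exponent contains an element $a\ne1$ such that any two conjugates of $a$ generate a subgroup of class at most~$2$, and any three a subgroup of class at most~$3$. Our proof begins with their construction.

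One motivation for Theorem~\ref{main} comes from profinite groups. Wilson \cite{wil} decomposed a periodic profinite group into finitely many pro-$p$ factors and Cartesian powers of simple groups. The pro-$p$ factors are locally finite by Zelmanov's theorem \cite{zel92}, and have finite exponent by the recent theorem of Peng and Yang \cite{py}. Together with these results, Theorem~\ref{main} gives the following refinement of Wilson's decomposition.

\begin{theorem}\label{profi}
A periodic profinite group has a finite series of closed characteristic subgroups such that every factor is either a Cartesian power of a finite simple group, or a pro-$p$ group topologically generated by its closed abelian normal subgroups.
\end{theorem}

This strengthens the conclusion of the main theorem of Khukhro and Shumyatsky~\cite{ks}.

\begin{corollary}\label{c-words}
Suppose that $w$ is a multilinear commutator word and $H$ is a profinite group such that every pronilpotent subgroup generated by $w$-values is periodic. Then the closed verbal subgroup $w(H)$ has a series as in Theorem~\ref{profi}.
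\end{corollary}

We do not settle the conjecture discussed in \cite{ks} that the exponent of $w(H)$ in a finite group $H$ is bounded in terms of $w$ and the orders of $w$-values. Our argument needs a bound for the exponent from the start.

Theorem~\ref{main} also extends to arbitrary exponents and to Engel groups.

\begin{corollary}\label{c-fin}
A finite group of exponent $n$ has a characteristic series, of length bounded in terms of $n$, in which every factor is either an $\mathscr F$-group or a direct product of non-abelian simple groups.
\end{corollary}

\begin{corollary}\label{c-engel}
A locally nilpotent $n$-Engel group has a series of verbal subgroups, of length bounded in terms of $n$, all of whose factors are $\mathscr F$-groups.
\end{corollary}

The preprint \cite{py} is used only in Theorem~\ref{profi} and Corollary~\ref{c-words}. The classification of finite simple groups is used only there and in Corollary~\ref{c-fin}.

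The proof of Theorem~\ref{main} takes place in a quotient $R$ of the group algebra of a relatively free group (\S\,\ref{s-alg}). In \S\,\ref{s-comm} we find a word $z$ such that certain products of the elements $Z=z(\mathbf a)-1$ vanish in~$R$. Lemma~\ref{l-col} and the arguments of \S\,\ref{s-comm} are those of Ren and Yue \cite[\S\S\,4--5]{ry}. We reprove them because we need them for words in boundedly many variables and for longer products. In \S\,\ref{s-thick} we obtain words satisfying $ZY_1\cdots Y_jZ=0$ for all $j$ up to any prescribed bound, where the $Y_i$ are arbitrary elements of the form $z(\mathbf b)-1$. These are analogues of Kostrikin's thick sandwiches, and the first step of the induction is essentially \cite[\S\,6]{ry}. The principal new step is in \S\,\ref{s-ab}, where an Engel law is used to pass from large finite thickness to an abelian normal closure.

\section{The algebra of a variety}\label{s-alg}

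We fix a prime power $q=p^e$. By \cite{zel90,zel91}, the locally finite groups of exponent dividing $q$ form a variety, which we denote by $\mathfrak B_q$. In \S\S\,\ref{s-alg}--\ref{s-ab}, $\mathfrak V$ is a nontrivial subvariety of $\mathfrak B_q$, and $G$ is the free group of $\mathfrak V$ on $x_1,x_2,\dots$. The subgroups $G_d=\langle x_1,\dots,x_d\rangle$ are finite $p$-groups. None of the bounds below depends on~$\mathfrak V$. We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$ in groups, and $[X,Y]=XY-YX$ for the Lie product in algebras.

By a \emph{word} we mean an element $z=z(\mathbf x)$ of $G$ together with a finite list $\mathbf x$ of free generators, called its variables, in terms of which it is expressed. A word can be evaluated on a tuple $\mathbf a$ of elements of any group in~$\mathfrak V$. We denote by $\rho(\mathbf a,\mathbf b)$ the number of places in which two tuples differ.

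Let $G^+$ be the free group of $\mathfrak V$ on $x_0,x_1,x_2,\dots$, and let $N$ be the normal closure of~$x_0$. Then $V=N/[N,N]N^p$ is a right $\mathbb F_pG$-module generated by the image $v_0$ of $x_0$. The semidirect product $V\rtimes G$ is a quotient of $G^+$ and so belongs to~$\mathfrak V$. Let $I$ be the annihilator of $v_0$ in $\mathbb F_pG$, and let $K=G\cap(1+I)$.

\begin{lemma}\label{l-alg}
{\rm (a)} The set $I$ is a two-sided ideal invariant under all endomorphisms of~$G$. In particular, $K$ is a fully invariant subgroup.

{\rm (b)} The group $K$ is soluble of derived length at most~$e$.
\end{lemma}

\begin{proof}
(a) For $g\in G$, the endomorphism of $G^+$ that fixes $G$ and sends $x_0$ to $x_0^g$ induces a module endomorphism of $V$ sending $v_0$ to $v_0g$. Hence $I$ is the annihilator of the whole module~$V$. The second assertion holds because every endomorphism of $G$ extends to an endomorphism of $G^+$ fixing~$x_0$.

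(b) It suffices to consider $K\cap G_n$ for each $n$. Let $A$ be a maximal abelian normal subgroup of $G_n$, so that $C_{G_n}(A)=A$, and let $A_i=A^{p^i}$. Given $b\in A_i$, consider the homomorphism $G^+\to G_n/A_{i+1}$ that is natural on $G_n$, sends $x_0$ to $bA_{i+1}$, and sends the other free generators to~$1$. It maps $N$ into the elementary abelian group $A_i/A_{i+1}$, and therefore factors through $V\rtimes G$. Hence $K\cap G_n$ centralizes $bA_{i+1}$. Thus $K\cap G_n$ stabilizes the series $A=A_0\ge\dots\ge A_e=1$, and its image in $G_n/A$ is nilpotent of class at most $e-1$.
\end{proof}

We set $R=\mathbb F_pG/I$. In calculations in $R$, elements of $G$ stand for their images. For a word $z$ and a tuple $\mathbf a$ over $G$ we write
$$
Z(\mathbf a)=z(\mathbf a)-1\in R.
$$
We denote by $L_z$ the linear span of all the $Z(\mathbf a)$. Note that $Z(\mathbf a)^g=Z(\mathbf a^g)$ for $g\in G$.

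\begin{lemma}\label{l-col}
Let $z$ be a word, let $g\in G$, and let $\mathbf a,\mathbf a'$ be tuples over~$G$. Suppose that $z(\mathbf a')$ commutes with $z(\mathbf b)^g$ for every tuple $\mathbf b$ over $V\rtimes G$ such that $\rho(\mathbf a,\mathbf b)\le1$. Then $Z(\mathbf a)\,g\,Z(\mathbf a')=0$.
\end{lemma}

\begin{proof}
The map $(v_1,\dots,v_n)\mapsto z(\mathbf a)^{-1}z(a_1v_1,\dots,a_nv_n)$ is a homomorphism $V^n\to V$, because $V$ is an abelian normal subgroup. Taking $v_j=[a_j,v_0]$ we obtain
$$
[z(\mathbf a),v_0]=\prod_{j=1}^n z(\mathbf a)^{-1}z(a_1,\dots,a_j^{v_0},\dots,a_n).
$$
Hence $z(\mathbf a')$ commutes with $[v_0,z(\mathbf a)]^g$. In additive notation, $v_0Z(\mathbf a)gZ(\mathbf a')=0$.
\end{proof}

Let $t,r$ be positive integers. A product $Z(\mathbf a_1)\cdots Z(\mathbf a_l)$ is \emph{$r$-paired} if $2\le l\le r$ and for every $i$ there is $j\ne i$ with $\rho(\mathbf a_i,\mathbf a_j)\le r$. We call a word $z$ \emph{$(t,r)$-thick} if the following two conditions hold.
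\begin{enumerate}
\item[(T1)] $Z(\mathbf a)Y_1\cdots Y_jZ(\mathbf a')=0$ whenever $0\le j<t$, $Y_1,\dots,Y_j\in L_z$, and $\rho(\mathbf a,\mathbf a')\le r$.
\item[(T2)] Every $r$-paired product is equal to zero.
\end{enumerate}

\section{Words with commuting values}\label{s-comm}

This section provides the basis for an induction on thickness. We follow \cite[\S\S\,4--5]{ry}.

\begin{proposition}\label{p-one}
For every $r$ there is $d=d(q,r)$ with the following property. If $\mathfrak V$ is non-abelian and $K\cap G_d=1$, then there is a nontrivial $(1,r)$-thick word in at most $d$ variables.
\end{proposition}

We call a variable of a word $z$ a \emph{pivot} if it commutes with~$z$. Every value $z(\mathbf a)$ then commutes with the corresponding entry of~$\mathbf a$.

\begin{lemma}\label{l-piv}
Let $m,s\ge1$ and $d=m+2q(s+1)$. Suppose that $\mathfrak V$ is non-abelian and $K\cap G_d=1$. Then there is a word $1\ne z\in[G,G]$ in at most $d$ variables that has at least $m$ pivots and satisfies $Z(\mathbf a)Z(\mathbf a')=0$ whenever $\rho(\mathbf a,\mathbf a')\le s$.
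\end{lemma}

\begin{proof}
Let $n=m+q(s+1)$, and choose $1\ne z_0\in[G_n,G_n]$ in the centre of~$G_n$. Let $x$ be one of $x_1,\dots,x_n$. Substituting $xv_0$ for $x$ in $z_0$ gives an element $z_0v$, with $v\in V$, that commutes with $xv_0$. Comparing the $V$-components of $(z_0v)(xv_0)$ and $(xv_0)(z_0v)$ we find $v_0(z_0-1)=v(x-1)$. Hence $z_0-1\in R(x-1)$.

Suppose that $z_i\ne1$ has been defined. Consider the words $z_i'$ obtained from $z_i$ by replacing at most $s+1$ variables with new ones. If $[z_i,z_i']\ne1$ for one of them, we set $z_{i+1}=[z_i,z_i']$; otherwise we stop.

Let $x$ be one of $x_1,\dots,x_n$ that has not been replaced in the construction of~$z_i$. We claim that $z_i$ commutes with $x$ and $z_i-1\in R(x-1)^{2^i}$. Indeed, these properties pass from $z_i$ to $z_i'$, which is the image of $z_i$ under an endomorphism fixing~$x$. Then both products $(z_i-1)(z_i'-1)$ and $(z_i'-1)(z_i-1)$ lie in $R(x-1)^{2^{i+1}}$, and hence so does
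$$
z_{i+1}-1=z_i^{-1}(z_i')^{-1}\bigl((z_i-1)(z_i'-1)-(z_i'-1)(z_i-1)\bigr).
$$

For $i\le q$, the word $z_i$ has at most $d$ variables, and at least $m$ of $x_1,\dots,x_n$ have not been replaced. Since $(x-1)^q=0$, the word $z_q$ would lie in $K$, contrary to $K\cap G_d=1$. So the process stops at some $z=z_i$ with $i<q$. Then in every group of $\mathfrak V$ the values of $z$ on two tuples differing in at most $s+1$ places commute. It remains to apply Lemma~\ref{l-col} with $g=1$.
\end{proof}

\begin{lemma}\label{l-rem}
Let $Q_1,\dots,Q_l$ be subgroups of a nilpotent group $Q$, and let $P\colon Q_1\times\dots\times Q_l\to(R,+)$ be a homomorphism in each argument. Suppose that for each $i$ there is a family of maps $\zeta\colon\prod_{k\ne i}Q_k\to Q_i$ whose values together generate $Q_i$, and each of which satisfies the following conditions.

{\rm (a)} The map $P$ vanishes whenever its $i$th argument is the value of $\zeta$ on the other arguments.

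{\rm (b)} For every $c$, multiplying an argument of $\zeta$ by an element of $\gamma_c(Q)$ does not change the value modulo $\gamma_{c+1}(Q)$.

Then $P=0$.
\end{lemma}

\begin{proof}
We use induction on~$l$. If $l=1$, then $P$ vanishes on generators of~$Q_1$. Let $l>1$ and suppose that $P\ne0$. Choose $c$ maximal such that $P$ has a nonzero value with some argument $b$ in $\gamma_c(Q)$. We may assume that this is the last argument, and we put $P_b=P(\,\cdot\,,\dots,\,\cdot\,,b)$.

Let $i<l$, let $\zeta$ belong to the $i$th family, and let $y\in Q_l$. We display only the arguments in places $i$ and $l$. By (a), (b), and the maximality of $c$,
$$
0=P(\zeta(yb),yb)=P(\zeta(y),yb)=P(\zeta(y),y)+P(\zeta(y),b)=P(\zeta(y),b).
$$
Hence $P_b$ satisfies the hypotheses of the lemma, with the families obtained by fixing the last argument of each $\zeta$ in all possible ways. By induction $P_b=0$, a contradiction.
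\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-one}]
Let $z$ be given by Lemma~\ref{l-piv} for $m=r^2+r2^r$ and $s=r+2^{r+1}$. Then (T1) holds for $t=1$, and we have to prove (T2).

Let $Z(\mathbf a_1)\cdots Z(\mathbf a_l)$ be $r$-paired. For each $i$ choose $i'\ne i$ with $\rho(\mathbf a_i,\mathbf a_{i'})\le r$. There are at most $r^2$ places in which some $\mathbf a_i$ differs from $\mathbf a_{i'}$. Choose pairwise disjoint sets $C_1,\dots,C_l$, of $2^r$ pivots each, that avoid these places. For each $i$, assign distinct pivots in $C_i$ to the subsets $J$ of the set of integers lying strictly between $i$ and~$i'$. Let $b_{iJ}$ be the entry of $\mathbf a_i$ at the pivot assigned to~$J$.

The entries of all the $\mathbf a_i$ generate a finite $p$-group~$Q$. Given $y_k\in Q$ for $k\ne i$, let $y_J$ be the product of the $y_k$, $k\in J$, in increasing order of indices. In the tuple $\mathbf a_i$ replace each entry $b_{iJ}$ by $b_{iJ}y_J$ if $i'<i$, and by $y_Jb_{iJ}$ if $i<i'$. Let $\zeta_i((y_k)_{k\ne i})$ be the value of $z$ on the resulting tuple. Since $z\in[G,G]$, the values of $z$ are unaffected by multiplying entries by central elements. Hence $\zeta_i$ satisfies condition (b) of Lemma~\ref{l-rem}.

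Let $(Q_1,\dots,Q_l)$ be the smallest system of subgroups of $Q$ such that $\zeta_i(\prod_{k\ne i}Q_k)\subseteq Q_i$ for all~$i$. By minimality, $Q_i$ is generated by $\zeta_i(\prod_{k\ne i}Q_k)$. It contains $\zeta_i(1,\dots,1)=z(\mathbf a_i)$. The generators of $Q_i$ are values of $z$ on tuples that differ from $\mathbf a_i$ only within~$C_i$. By the choice of $s$ it follows that
\begin{equation}\label{e-zero}
(y-1)(y'-1)=(y'-1)(y-1)=0\qquad\text{for }y\in Q_i,\ y'\in Q_i\cup Q_{i'}.
\end{equation}
In particular, $P(y_1,\dots,y_l)=(y_1-1)\cdots(y_l-1)$ is a homomorphism in each argument on $Q_1\times\dots\times Q_l$.

We now verify condition (a). Let $y_k\in Q_k$ for $k\ne i$, and let $y_i$ be the corresponding value of~$\zeta_i$. The element $b_{iJ}$ is also an entry of $\mathbf a_{i'}$ at a pivot outside $C_{i'}$, so it centralizes~$Q_{i'}$. If $i'<i$, then $y_i$ commutes with $b_{iJ}y_J$, and by \eqref{e-zero}
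$$
(y_{i'}-1)\,y_J\,(y_i-1)=b_{iJ}^{-1}(y_{i'}-1)(y_i-1)b_{iJ}y_J=0.
$$
If $i<i'$, then $y_i$ commutes with $y_Jb_{iJ}$, and
$$
(y_i-1)\,y_J\,(y_{i'}-1)=y_Jb_{iJ}(y_i-1)(y_{i'}-1)b_{iJ}^{-1}=0.
$$
The product of the factors $y_k-1$ strictly between places $i$ and $i'$ is a linear combination of the~$y_J$, so (a) holds. Lemma~\ref{l-rem} gives $P=0$, and in particular $Z(\mathbf a_1)\cdots Z(\mathbf a_l)=0$.
\end{proof}

\section{Increasing the thickness of words}\label{s-thick}

Our aim in this section is the following proposition.

\begin{proposition}\label{p-thick}
For any $t,r$ there is $d=d(q,t,r)$ with the following property. If $\mathfrak V$ is non-abelian and $K\cap G_d=1$, then there is a nontrivial $(t,r)$-thick word in at most $d$ variables.
\end{proposition}

In the next two lemmas, $z$ is a $(t,r^*)$-thick word, where $r^*\ge2t^2+3t+4$. The letters $A,B,A_i,T_i,T_i',Y_i$ denote elements $Z(\mathbf a)$ with specified tuples~$\mathbf a$. We call two of them \emph{close} if their tuples differ in at most $r^*$ places.

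If $t\ge2$, then $Y_2^2=Y_2Y_1Y_2=0$ by (T1), whence
\begin{equation}\label{e-conj}
Y_1^{1+Y_2}=(1-Y_2)Y_1(1+Y_2)=Y_1+[Y_1,Y_2].
\end{equation}
So for $t\ge2$ the space $L_z$ is a Lie algebra. By (T1) it follows, for every $t\ge 1$, that
\begin{equation}\label{e-sym}
AY_1\cdots Y_tB\ \text{ is symmetric in }Y_1,\dots,Y_t\text{ when $A$ and $B$ are close.}
\end{equation}

\begin{lemma}\label{l-long}
Suppose that $A_i$ is close to $A_{i+1}$ for $i=1,2,3$, and $T_i$ is close to $T_i'$ for $i=1,\dots,t$. Then for arbitrary $Y_1,\dots,Y_t$,
$$
A_1T_1\cdots T_tA_2\cdot Y_1\cdots Y_t\cdot A_3T_1'\cdots T_t'A_4=0.
$$
\end{lemma}

\begin{proof}
Let $\Omega=A_2Y_1\cdots Y_tA_3T_1'\cdots T_t'A_4$. For $S\subseteq\{1,\dots,t\}$, consider a monomial $M$ of length at most $t+2t|S|$ in the letters $T_1,\dots,T_t$ and $Y_i$, $i\in S$, in which each of these letters occurs. We prove by downward induction on $|S|$ that $A_1M\Omega=0$. The lemma follows by taking $S=\varnothing$.

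Let $g=\prod_{i\notin S}(1+Y_i)$ and $Y_S=\prod_{i\in S}Y_i$. The product
$$
A_1^g\,M\,A_2^g\,Y_S\,A_3T_1'\cdots T_t'A_4
$$
is $r^*$-paired and therefore equal to zero. By (T1) and \eqref{e-sym} we have $A_2\,g\,Y_SA_3=A_2Y_1\cdots Y_tA_3$. Hence
$$
A_1\,gMg^{-1}\,\Omega=0.
$$
If $S=\{1,\dots,t\}$, then $g=1$ and we are done. In general, $gMg^{-1}-M$ is a linear combination of monomials obtained from $M$ by adjoining between $1$ and $2t$ letters $Y_i$ with $i\notin S$. Their contributions vanish by the induction hypothesis.
\end{proof}

\begin{lemma}\label{l-comm}
Suppose that $A$ and $B$ are close, and let $g=(1+T_1)\cdots(1+T_t)$. Then the group commutator of $(1+A)^g$ and $1+B$ is equal to $1+U$, where
$$
U=AT_1\cdots T_tB-(-1)^tBT_1\cdots T_tA.
$$
Moreover, $U\in L_z$.
\end{lemma}

\begin{proof}
Let $X=A^g$, $E=AT_1\cdots T_tB$, and $E'=BT_1\cdots T_tA$. We have $T_iE=E'T_i=0$ for all~$i$. For $t=1$ this holds by (T2). For $t\ge2$ it follows from \eqref{e-sym} and the equation $T_iAT_i=0$. Using (T1) and \eqref{e-sym} we obtain
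$$
XB=g^{-1}E=E,\qquad BX=(-1)^tE'g=(-1)^tE'.
$$
Next, $BXB=BE=0$ because $BA=0$, and $XBX=\pm AT_1\cdots T_tBT_1\cdots T_tAg=0$ by~(T2). Since also $X^2=B^2=0$, the group commutator is
$$
(1-X)(1-B)(1+X)(1+B)=1+XB-BX=1+U.
$$
Finally, $U=X^{1+B}-X\in L_z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-thick}]
We use induction on $t$, for all $r$ simultaneously. The basis is Proposition~\ref{p-one}. Let
$$
r^*=(t+2)r+2t^2+3t+4,
$$
and suppose that $z\ne1$ is a $(t,r^*)$-thick word in $n$ variables. It suffices to find a nontrivial $(t+1,r)$-thick word in at most $(t+2)n$ variables. Consider the words
\begin{equation}\label{e-u}
u=\bigl[z(\mathbf x)^{z(\mathbf y_1)\cdots z(\mathbf y_t)},\ z(\mathbf x')\bigr].
\end{equation}
Here $\mathbf x,\mathbf y_1,\dots,\mathbf y_t$ are disjoint lists of variables, and $\mathbf x'$ is obtained from $\mathbf x$ by replacing at most $r+1$ variables with new ones.

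Suppose first that all the words \eqref{e-u} are trivial, so that they are laws in $V\rtimes G$. By Lemma~\ref{l-col}, for $\rho(\mathbf a,\mathbf a')\le r$ and $Y_i=Z(\mathbf b_i)$ we have
$$
Z(\mathbf a)(1+Y_1)\cdots(1+Y_t)Z(\mathbf a')=0.
$$
By (T1) this reduces to $Z(\mathbf a)Y_1\cdots Y_tZ(\mathbf a')=0$. Thus $z$ itself is $(t+1,r)$-thick.

Now suppose that one of the words $u$ is nontrivial. We claim that it is $(t+1,r)$-thick. By Lemma~\ref{l-comm}, $L_u\subseteq L_z$, and each element $u(\mathbf c)-1$ is a linear combination of products $A_1T_1\cdots T_tA_2$ in which the tuples of $A_1$ and $A_2$ differ in at most $r+1$ places. Let $\rho(\mathbf c,\mathbf c')\le r$, and let $A_3T_1'\cdots T_t'A_4$ be one of the products for $u(\mathbf c')-1$. Then the tuples of $T_i$ and $T_i'$ differ in at most $r$ places, and those of $A_2$ and $A_3$ in at most $2r+1$ places.

Condition (T1) for $u$ now follows from (T1) for $z$ when $j<t$, and from Lemma~\ref{l-long} when $j=t$. An $r$-paired product for $u$ is a linear combination of $r^*$-paired products for $z$, which gives (T2).
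\end{proof}

\section{Words with abelian normal closure}\label{s-ab}

We now prove the key proposition, from which Theorem~\ref{main} follows by a short induction.

\begin{proposition}\label{p-key}
There is $d=d(q)\ge1$ with the following property. If $K\cap G_d=1$, then there is a word $a\in G_d\setminus K$ such that $[a,a^g]\in K$ for all $g$ in the verbal subgroup $a(G)$.
\end{proposition}

We need a lemma from linear algebra. Let $L$ be a vector space over $\mathbb F_p$ and $s$ a positive integer. For $Y\in L$, let $D_i(Y)$ be the copy of $Y$ in the $i$th summand of $L^{\oplus s}$. For $\alpha\subseteq\{1,\dots,s\}$ put
$$
D_\alpha(Y)=\sum_{i\in\alpha}D_i(Y).
$$
Let $S=\bigoplus_\nu S_\nu$ be the symmetric algebra of $L^{\oplus s}$. By a monomial we mean a product of elements of the form $D_j(Y)$. Its \emph{$i$-degree} is the number of factors with $j=i$.

\begin{lemma}\label{l-sep}
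Let $\varphi_\alpha\colon S_\nu\to R$, for $\alpha\subseteq\{1,\dots,s\}$, be linear maps satisfying the following conditions.

{\rm (a)} Every $\varphi_\alpha$ vanishes on each monomial that has $i$-degree less than $2^s$ for some~$i$.

{\rm (b)} $\sum_\alpha\varphi_\alpha\bigl(fD_\alpha(Y_1)\cdots D_\alpha(Y_l)\bigr)=0$ whenever $0\le l<2^s$, $f\in S_{\nu-l}$, and $Y_1,\dots,Y_l\in L$.

Then all the $\varphi_\alpha$ are zero.
\end{lemma}

\begin{proof}
Suppose that $\varphi_\beta\ne0$; then $\nu\ge2^s$ by (a). Take arbitrary elements $Y_\delta\in L$ indexed by the subsets $\delta\ne\beta$, and take $f\in S_{\nu-2^s+1}$. Then
$$
\sum_\alpha\varphi_\alpha\Bigl(f\prod_{\delta\ne\beta}\bigl(D_\alpha(Y_\delta)-D_\delta(Y_\delta)\bigr)\Bigr)=0.
$$
Indeed, we can expand the product, absorb the factors $D_\delta(Y_\delta)$ into $f$, and apply~(b). Every summand with $\alpha\ne\beta$ has a zero factor. Hence
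\begin{equation}\label{e-sep}
\varphi_\beta\Bigl(f\prod_{\delta\ne\beta}\bigl(D_\beta(Y_\delta)-D_\delta(Y_\delta)\bigr)\Bigr)=0.
\end{equation}

On the other hand, let $\psi\ne0$ be a linear map on some $S_\mu$ that vanishes on each monomial having some $i$-degree less than $m$, where $m\ge1$. Let $D=\sum_j\lambda_jD_j$, where $\lambda_i\ne0$ for some fixed~$i$. Among the monomials on which $\psi$ is nonzero, choose one of least $i$-degree and write it as $f_0D_i(Y)$. For $j\ne i$ the monomial $f_0D_j(Y)$ has smaller $i$-degree, so
$$
\psi(f_0D(Y))=\lambda_i\psi(f_0D_i(Y))\ne0.
$$
Thus $f\mapsto\psi(fD(Y))$ is a nonzero linear map on $S_{\mu-1}$. It vanishes on each monomial having some $j$-degree less than $m-1$.

We apply this observation $2^s-1$ times, starting with $\psi=\varphi_\beta$ and $m=2^s$, and taking for $D$ each of the differences $D_\beta-D_\delta$ in turn. This produces elements $Y_\delta$ and $f$ that violate~\eqref{e-sep}.
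\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-key}]
If $\mathfrak V$ is abelian, we take $a=x_1$. Assume that it is not. Let $c$ be the nilpotency class of the free two-generator group of~$\mathfrak B_q$. Put
$$
k_0=1,\qquad k_{i+1}=4^{k_i},\qquad t=4^{k_c}+4k_c.
$$
For $d$ sufficiently large in terms of $q$, Proposition~\ref{p-thick} gives a $(t,1)$-thick word $z\notin K$ whose number of variables is bounded in terms of~$q$. Let $L=L_z$, and let $\mathscr Y$ be the set of all elements $\pm Z(\mathbf a)$. Then $0\in\mathscr Y$, and $1+\mathscr Y$ consists of the images of the values of $z$ and their inverses. By \eqref{e-conj}, $L$ is a Lie algebra, and by (T1)
\begin{equation}\label{e-th}
YX_1\cdots X_jY=0\qquad\text{for }Y\in\mathscr Y,\ X_1,\dots,X_j\in L,\ 0\le j<t.
\end{equation}

For a finite set of letters, let $C$ be the quotient of the free associative $\mathbb F_p$-algebra with $1$ on these letters by the span of the monomials containing a repeated letter. Every assignment of elements of $\mathscr Y$ to at most $t$ letters extends to a homomorphism $C\to R$. Indeed, in a monomial with a repetition, a closest pair of equal letters is separated by fewer than $t$ letters, so \eqref{e-th} applies.

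The \emph{full component} $f^\circ$ of $f\in C$ is the sum of the terms of $f$ that involve all the letters. It is a multilinear polynomial, and by inclusion and exclusion
\begin{equation}\label{e-ie}
f^\circ=\sum_J(-1)^{|J|}f_J.
\end{equation}
Here $J$ runs over all sets of letters, and $f_J$ is obtained from $f$ by replacing the letters in $J$ with zero.

\medskip
{\it Choice of the word $a$.} Let $\mathscr P_k$ be the set of products of $k$ elements of $1+\mathscr Y$. These sets are closed under inversion and increase with~$k$. Let $n(k)$ be the least positive integer $n$ such that the group commutator $[y,{}_nx]=[y,x,\dots,x]$ is trivial for all $x,y\in\mathscr P_k$. The function $n(k)$ is non-decreasing and bounded by~$c$. Hence there is $k\le k_c$ such that
$$
n(k)=n(4^k)=:n.
$$
If $n=1$, then the values of $z$ commute modulo $K$ and we take $a=z$. So let $n\ge2$ and put $W(x,y)=[y^{-1},{}_{n-1}x]$. Since $[g,x]=(x^g)^{-1}x$, we have $[g,{}_nx]=W(x,x^g)^x$. Therefore
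\begin{equation}\label{e-engel}
W(x,x^g)=1\qquad\text{for all }x,g\in\mathscr P_{4^k},
\end{equation}
whereas $W(x,y)\ne1$ for some $x,y\in\mathscr P_k$.

Choose $s$ minimal such that, for some $j$ and some $Z_1,\dots,Z_s\in\mathscr Y$,
\begin{equation}\label{e-a}
W\bigl((1+Z_1)\cdots(1+Z_j),\ (1+Z_{j+1})\cdots(1+Z_s)\bigr)\ne1.
\end{equation}
Then $s\le2k$. Since $K$ is fully invariant, we can take $1+Z_i=z(\mathbf x_i)^{\pm1}$ for disjoint lists of variables $\mathbf x_1,\dots,\mathbf x_s$. The left-hand side of \eqref{e-a} is then the image of a word $a\in z(G)\setminus K$. The number of variables of $a$ is bounded in terms of $q$, so after increasing $d$ we can assume that $a\in G_d$. Put $A=a-1\in R$.

For $\alpha\subseteq\{1,\dots,s\}$, let $h_\alpha(\xi_1,\dots,\xi_s)$ be the full component of
$$
W\Bigl(\prod_{i\notin\alpha}(1+\xi_i),\ \prod_{i\in\alpha}(1+\xi_i)\Bigr),
$$
with factors in increasing order of indices. We regard $h_\alpha$ also as a linear map $L^{\otimes s}\to R$. Let $\theta=Z_1\otimes\dots\otimes Z_s$ and $\omega=\{j+1,\dots,s\}$. By \eqref{e-ie} and the minimality of $s$,
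\begin{equation}\label{e-A}
A=h_\omega(\theta).
\end{equation}

\medskip
{\it Linearization of the Engel law.} Let $T=\bigoplus_\nu T_\nu$ be the tensor algebra of $L^{\oplus s}$. It acts on $L^{\otimes s}$ on the right, with $D_i(Y)$ replacing the $i$th factor $X_i$ by $[X_i,Y]$.

\begin{lemma}\label{l-lin}
If $0\le l<2^s$, $\tau\in L^{\otimes s}$, and $Y_1,\dots,Y_l\in L$, then
$$
\sum_\alpha h_\alpha\bigl(\tau D_\alpha(Y_1)\cdots D_\alpha(Y_l)\bigr)=0.
$$
\end{lemma}

\begin{proof}
Consider the algebra $C$ on the letters $\xi_1,\dots,\xi_s,\eta_1,\dots,\eta_l$. Put $x=\prod_i(1+\xi_i)$ and $g=\prod_m(1+\eta_m)$. We have $s,l\le4^k$ and $s+l\le t$. By \eqref{e-engel} and \eqref{e-ie}, the full component of $W(x,x^g)$ vanishes on $\mathscr Y$. Being multilinear, it vanishes on~$L$. It remains to compute this component.

Since $x^g=\prod_i(1+\xi_i^g)$, we can expand $W(x,x^g)$ as a polynomial in the $\xi_i$ and the~$\xi_i^g$. A monomial contributes to the full component only if, for each $i$, it has exactly one factor from $\{\xi_i,\xi_i^g\}$. The monomials of this kind that use $\xi_i^g$ precisely for $i\in\alpha$ add up to $h_\alpha$ with $\xi_i^g$ substituted for $\xi_i$ for all $i\in\alpha$.

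Conjugation by $1+\eta_m$ acts on $C$ as $f\mapsto f+[f,\eta_m]$. Hence
$$
\xi_i^g=\sum_{m_1<\dots<m_b}[\xi_i,\eta_{m_1},\dots,\eta_{m_b}],
$$
where $b\ge0$ and the Lie products are left-normed. So the full component is obtained by distributing $\eta_1,\dots,\eta_l$ in all possible ways among the places $i\in\alpha$, keeping their order. This is exactly the action of $D_\alpha(\eta_1)\cdots D_\alpha(\eta_l)$.
\end{proof}

We now finish the proof of Proposition~\ref{p-key}. Define linear maps $\Phi_\alpha\colon T\to R$ by
$$
\Phi_\alpha(f)=A\cdot h_\alpha(\theta f).
$$
We claim that they are all zero. Otherwise, let $\nu$ be minimal such that some $\Phi_\alpha$ is nonzero on~$T_\nu$. As operators on $L^{\otimes s}$, the elements $D_i(Y)$ and $D_{i'}(Y')$ commute for $i\ne i'$, and $[D_i(Y),D_i(Y')]=D_i([Y,Y'])$. By the minimality of $\nu$, the restrictions of the $\Phi_\alpha$ to $T_\nu$ therefore induce linear maps $\varphi_\alpha\colon S_\nu\to R$. These maps satisfy condition (b) of Lemma~\ref{l-sep} by Lemma~\ref{l-lin}.

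To verify condition (a), let $f\in T_\nu$ be a monomial of $i$-degree $m<2^s$. The $i$th factor of $\theta f$ has the form $[Z_i,Y_1,\dots,Y_m]$, and each of the other factors is a single element of~$L$. By \eqref{e-A}, $\Phi_\alpha(f)$ is a linear combination of products that contain $Z_i$ twice, once from $A$ and once from $h_\alpha(\theta f)$. The number of elements of $L$ between these two occurrences is at most
$$
2(s-1)+m<4k+4^k\le t.
$$
Hence $\Phi_\alpha(f)=0$ by \eqref{e-th}. Lemma~\ref{l-sep} now shows that all the $\varphi_\alpha$ are zero, and this contradiction proves the claim.

Finally, let $g\in a(G)$. Since $a(G)\le z(G)$, the image of $g$ in $R$ is a product of elements $1+Y$ with $Y\in\mathscr Y$. By \eqref{e-conj}, simultaneous conjugation of all tensor factors by $1+Y$ is the operator $\prod_i(1+D_i(Y))$. Thus $A^g=h_\omega(\theta f)$ for some $f\in T$, and $AA^g=\Phi_\omega(f)=0$. Replacing $g$ by $g^{-1}$ and conjugating, we also get $A^gA=0$. So $a$ and $a^g$ commute in $R$, that is, $[a,a^g]\in K$.
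\end{proof}

\section{Main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Recall that $q=p^e$, and let $d=d(q)$ be given by Proposition~\ref{p-key}. For a subvariety $\mathfrak V$ of $\mathfrak B_q$, let $p^{m(\mathfrak V)}$ be the order of its free $d$-generator group. We prove by induction on $m(\mathfrak V)$ that every group $H\in\mathfrak V$ has a series of the required kind of length at most $(e+1)m(\mathfrak V)$. We can then put $l(q)=(e+1)m(\mathfrak B_q)$.

If $m(\mathfrak V)=0$, then $\mathfrak V$ is trivial. Otherwise let $G$ and $K$ be as in \S\,\ref{s-alg}. Let $H_1$ be the verbal subgroup of $H$ defined by the words in~$K$. By Lemma~\ref{l-alg}, $H_1$ is soluble of derived length at most~$e$. Its derived series consists of verbal subgroups of $H$ and has abelian factors.

If $K\cap G_d\ne1$, then $H/H_1$ lies in a subvariety with a smaller value of $m$, and the result follows by induction.

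Suppose that $K\cap G_d=1$, and let $a$ be the word given by Proposition~\ref{p-key}. Let $b$ be a value of $a$ in $H$, and let $h\in a(H)$. There is a homomorphism $G\to H$ that sends $a$ to $b$ and sends some element of $a(G)$ to~$h$. Hence $[b,b^h]\in H_1$. Thus every $a$-value has abelian normal closure in $a(H)H_1/H_1$, and this factor is an $\mathscr F$-group. Since $1\ne a\in G_d$, the quotient $H/a(H)H_1$ lies in a subvariety with a smaller value of $m$, and the result again follows by induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-baer}]
The least nontrivial term of the series in Theorem~\ref{main} is a characteristic subgroup and an $\mathscr F$-group. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{profi}]
By Wilson's theorem \cite[Theorem~1]{wil}, a periodic profinite group has a finite series of closed characteristic subgroups whose factors are pro-$p$ groups or Cartesian powers of finite simple groups. So it suffices to consider a periodic pro-$p$ group~$P$. It is locally finite by \cite{zel92} and has finite exponent by \cite[Theorem~1.1]{py}.

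Theorem~\ref{main} gives a series $1=P_0\le\dots\le P_l=P$ of abstract verbal subgroups whose factors are $\mathscr F$-groups. The closures $\overline P_i$ are characteristic. The image of $P_{i+1}$ in $\overline P_{i+1}/\overline P_i$ is a dense subgroup generated by its abelian normal subgroups. The closures of these subgroups are abelian and normal in $\overline P_{i+1}/\overline P_i$, and they generate it topologically.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-words}]
The closed subgroup $w(H)$ is locally finite by \cite[Theorem~1.1]{ks}, so Theorem~\ref{profi} applies to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-fin}]
The nonsoluble length of a finite group of exponent $n$, and the Fitting heights of its soluble sections, are bounded in terms of $n$; see \cite{hh} and \cite[Theorem~1.4]{ks2}. Hence the group has a characteristic series of bounded length whose factors are groups of prime-power order or direct products of non-abelian simple groups. We apply Theorem~\ref{main} to the factors of the first kind.
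\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-engel}]
Let $H$ be a locally nilpotent $n$-Engel group. By the theorem of Burns and Medvedev \cite{bm}, there are numbers $m$ and $c$, depending only on $n$, such that $H^m$ is nilpotent of class at most~$c$. The lower central series of $H^m$ consists of verbal subgroups of $H$ and has abelian factors. The quotient $H/H^m$ is the direct product of its Sylow subgroups. So its power subgroups give a series of bounded length whose factors are locally finite groups of prime-power exponents dividing~$m$. It remains to apply Theorem~\ref{main} to these factors.
\end{proof}

\end{document}
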